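\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\p}{\partial}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\gen}{\mathsf{g}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}

\title{Scattering at non-oscillatory big bang singularities\\ for the Einstein-scalar field system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

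\begin{abstract}
For the Einstein equations with a massless scalar field, we prove that the map from final data at a big bang singularity to initial data is a diffeomorphism onto an open set. This was conjectured by N\"utzi, Reiterer and Trubowitz for anisotropic data in three space dimensions. Our theorem holds on every closed manifold of dimension $n\geq2$, for all smooth subcritical final data, and it includes vacuum when $n\geq10$. The Kasner exponents may coincide or cross in any way. We also determine which final data give isometric spacetimes. In the massless case, we remove the hypothesis of distinct eigenvalues from the big bang formation theorem of Oude Groeniger, Petersen and Ringstr\"om. The proofs use a harmonic time function, an interaction picture, and an interpolation argument showing that coincident exponents do not affect decay rates.
\end{abstract}

\tableofcontents

\section{Introduction}

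This paper is about singular solutions of
\begin{equation}\label{eq:esf}
\Ric_g=2\,d\phi\otimes d\phi,\qquad \Box_g\phi=0
\end{equation}
on $[T,\infty)\times M$, where $M$ is a closed connected manifold of dimension $n\geq2$. The time coordinate is $\tau$ and the singularity is at $\tau=\infty$. The heuristics of \cite{bk,dhs} predict solutions that approach a Kasner solution over each point of $M$, with exponents subject to an open condition called subcriticality.

N\"utzi, Reiterer and Trubowitz \cite{nrt} construct smooth solutions of this kind from asymptotic data, which they call final data. Their theorem is for $M=\mathbb T^3$ and for data that are diagonal in a global smooth frame. They conjecture that, near anisotropic data, the map from final data to initial data is a diffeomorphism onto an open set. We prove this in a metric formulation, with no restriction on dimension, topology or anisotropy.

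Subsection \ref{sec:data} defines the two kinds of data, Subsection \ref{sec:results} states the results, and Subsection \ref{sec:review} compares them with the literature.

\subsection{Initial data and final data}\label{sec:data}

We use metrics with zero shift and harmonic time,
\begin{equation}\label{eq:gauge}
g=-N^2d\tau^2+h,\qquad N=e^\nu,\qquad \Box_g\tau=0 .
\end{equation}
A \emph{state} is a tuple $\y=(h,K,\nu,\phi,\psi)$ of smooth fields on $M$: a Riemannian metric, an $h$-self-adjoint endomorphism of $TM$, and three functions. Through $(h,hK,\nu,\phi,\psi)$, the states form an open subset of a Fr\'echet space. A solution defines a curve of states by $\p_\tau h=-2hK$ and $\p_\tau\phi=\psi$. We always write
\[
\theta=\tr K,\qquad P=\theta-K .
\]
The eigenvalues of $K$ are $p_i$, and those of $P$ are $q_i=\theta-p_i$. The condition $\Box_g\tau=0$ reads $\p_\tau\nu=-\theta$. Set
\begin{align*}
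H_0&=\theta^2-\tr K^2-2\psi^2, &
J&=\dv_hK-d\theta+d\nu\circ P+2\psi\,d\phi,\\
H&=H_0+N^2(\mathrm{Scal}_h-2|d\phi|_h^2), &
m(K)&=\min_{i\neq j,\;k}\,(\theta-p_i-p_j+p_k).
\end{align*}
In the minimum, $k$ may equal $i$ or $j$. Hence $q_i\geq m(K)$, and $m(K)>0$ implies $\theta>0$. The sets of initial data and of final data are
\[
\CC=\{H=0,\ J=0\},\qquad
\CC_\infty=\{H_0=0,\ J=0,\ m(K)>0\}.
\]
An element of $\CC$ is a solution of the Einstein constraint equations together with an arbitrary lapse. The inequality $m(K)>0$ is subcriticality. For $n=3$ it says $p_1,p_2,p_3>0$.

For functions $\alpha>0$ and $\beta$ on $M$ define
\begin{equation}\label{eq:repar}
\y^{\alpha,\beta}=(he^{-2\beta K},\ \alpha K,\ \nu-\beta\theta+\log\alpha,\ \phi+\beta\psi,\ \alpha\psi),
\qquad \Psi_\tau\y=\y^{1,\tau}.
\end{equation}
The flow $\Psi$ is Kasner evolution, separately over each point. The maps $\y\mapsto\y^{\alpha,\beta}$ form a group, which reparametrizes this evolution by $\tau\mapsto\alpha\tau+\beta$. We say that a solution \emph{has final data $\x$} if $\Psi_{-\tau}\y(\tau)\to\x$ in $C^\infty$ as $\tau\to\infty$.

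\subsection{Summary of the main results}\label{sec:results}

The sets $\CC$ and $\CC_\infty$ carry the $C^\infty$ topology, but they need not be manifolds. We call a map on a subset of a Fr\'echet space smooth if it is the restriction of a smooth map on an open set. A diffeomorphism is a bijection that is smooth in both directions.

\begin{theorem}[Scattering]\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\geq2$.
\begin{enumerate}[a)]
\item Existence and uniqueness: For every $\x\in\CC_\infty$ there are $T\geq0$ and a smooth solution of \eqref{eq:esf}, \eqref{eq:gauge} on $[T,\infty)\times M$ with final data $\x$. Two such solutions agree where both are defined. In every $C^k$ norm,
\[
\Psi_{-\tau}\y(\tau)-\x=\Oh(e^{-\sigma\tau})\qquad\text{for all }\sigma<\min_Mm(K),
\]
where $K$ is that of $\x$.
\item The scattering map: Let $\UU\subset\CC_\infty$ be the set where one can take $T=0$. It is open, and for every $\x\in\CC_\infty$ it contains $\Psi_T\x$ for all large $T$. The map
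\[
S:\UU\to\CC,\qquad \x\mapsto\y(0)
\]
is a diffeomorphism onto an open subset $\VV$ of $\CC$.
\item The singularity: These solutions reach $\tau=\infty$ in finite proper time and have particle horizons. The Kretschmann scalar tends to infinity, uniformly on $M$.
\item Gauge equivalence: The solutions with final data $\x,\x'\in\CC_\infty$ are isometric near $\tau=\infty$ if and only if $\varphi^*\x'=\x^{\alpha,\beta}$ for a diffeomorphism $\varphi$ of $M$ and smooth functions $\alpha>0$, $\beta$.
\end{enumerate}
\end{theorem}

In d), an isometry must preserve $\phi$, and its domain and image must each contain a set $[T,\infty)\times M$.

The next theorem is a criterion for membership in $\VV$. Consider Cauchy data for \eqref{eq:esf} on $M$ that satisfy the constraints, with metric $h$, scalar field $\phi$ and mean curvature $\vartheta>1$. Let $\mathcal K$ be the Weingarten map divided by $\vartheta$, and $\Phi_1$ the normal derivative of $\phi$ divided by $\vartheta$. Following \cite{opr}, set
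\[
\mathcal H=h(\vartheta^{\mathcal K}\cdot,\vartheta^{\mathcal K}\cdot),\qquad \Phi_0=\phi+\Phi_1\log\vartheta .
\]

\begin{theorem}[Big bang formation without an eigenvalue gap]\label{thm:form}
Fix a reference metric on $M$. For every $m_0>0$ there is an integer $k$, and then for every $\Lambda$ a number $\vartheta_0$, such that the following holds. If
\[
m(\mathcal K)\geq m_0,\qquad
\|\mathcal H^{-1}\|_{C^0}+\|(\mathcal H,\mathcal K,\Phi_0,\Phi_1,d\log\vartheta)\|_{C^k}\leq\Lambda,\qquad
\vartheta\geq\vartheta_0,
\]
then, for a suitable lapse and with $\tau$ increasing in the contracting direction, the data lie in $\VV$.
\end{theorem}

\begin{remark}[The final data of \cite{nrt}]\label{rem:nrt}
These are tuples $(D_1,D_2,D_3,p_1,p_2,p_3,p_0,\zeta,\chi)$. Let $h$ make the frame $e^{-\zeta}D_i$ orthonormal, and set $KD_i=p_iD_i$, $\nu=\zeta$, $\phi=\sqrt3\chi$, $\psi=\sqrt3p_0$. The asymptotic constraints of \cite{nrt} become $H_0=0$ and $\frac12J(D_i)=0$. Thus their final data are the elements of $\CC_\infty$ with $n=3$ and a global smooth orthonormal eigenframe. For their smallness condition, see Remark \ref{rem:small}.
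\end{remark}

\begin{remark}[Normalized final data]
Each orbit of \eqref{eq:repar} with $\theta>0$ contains exactly one state with $\theta=1$ and $\nu=0$. For such states, $H_0=J=0$ means $\tr K^2+2\psi^2=1$ and $\dv_hK+2\psi\,d\phi=0$. Up to conventions for the scalar field, these are Ringstr\"om's data on the singularity \cite{ri,fgr}, without the requirement of distinct eigenvalues. By d), their diffeomorphism classes correspond bijectively to the isometry classes near $\tau=\infty$ of our solutions.
\end{remark}

\begin{remark}[Examples]
\leavevmode
\begin{itemize}
\item Any metric $h$, with $K=1/n$, $\nu=\phi=0$ and $2\psi^2=1-1/n$, gives final data. So $\VV$ is nonempty for every $M$. This includes $S^4$, where no $K$ has everywhere distinct eigenvalues.
\item On the flat $\mathbb T^3$ let $K$ have diagonal entries $\frac13$ and off-diagonal entries $K_{12}=0$, $K_{13}=\epsilon\sin x^2$, $K_{23}=\epsilon\sin x^1$, with $\epsilon\ne0$ small. With $\nu=\phi=0$ and $2\psi^2=1-\tr K^2$, these are final data. Two of the exponents are $\frac13\pm\epsilon(\sin^2x^1+\sin^2x^2)^{1/2}$. They are not differentiable, and there is no continuous eigenframe.
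\item By uniqueness and the symmetry $\phi\mapsto-\phi$, both $S$ and $S^{-1}$ preserve the condition $\phi=\psi=0$. So the theorems hold for vacuum, where subcritical exponents exist if $n\geq10$ \cite{dhs}.
\end{itemize}
\end{remark}

\subsection{Review of earlier work}\label{sec:review}

\emph{From final data to solutions.}
Real analytic solutions were constructed by Andersson and Rendall \cite{ar}, and in all dimensions in \cite{dhrw}. These papers allow coincident exponents. For smooth data without symmetry, the results known to us have $n=3$. Besides \cite{nrt}, there is the isotropic case of Anguige and Tod \cite{at}, and the vacuum construction of Fournodavlos and Luk \cite{fl}, localized in \cite{af}. Closest to a) is the existence and uniqueness theorem of Franco-Grisales \cite{fg1}, for all closed 3-manifolds. The results \cite{fl,af,fg1} require everywhere distinct exponents.

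\emph{From initial data to the singularity.}
Stable big bang formation was proved by Rodnianski and Speck \cite{rs,rs2}, and for all subcritical Kasner solutions by Fournodavlos, Rodnianski and Speck \cite{frs}. See \cite{bo,zh} for local versions. Oude Groeniger, Petersen and Ringstr\"om \cite{opr} gave a criterion that needs no background solution. They assume constant mean curvature and a lower bound on the gaps between eigenvalues, and they describe the statement without gaps as the natural goal. Franco-Grisales and Ringstr\"om \cite{fgr} showed that these solutions induce complete data on the singularity, and \cite{fg2} is a local version for $n=3$. The complete data in \cite{fgr,fg2} are obtained only where the exponents are distinct.

\emph{The scattering map.}
Li \cite{li} proved a scattering isomorphism for the equations linearized at a subcritical Kasner solution. We know of no earlier nonlinear statement like b) without symmetry, even for distinct exponents.

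\emph{Origin of the methods.}
Several ingredients of our proof come from earlier work.
\begin{itemize}
\item The use of an interaction picture is proposed in the discussion section of \cite{nrt}. Our variables are close to the expansion normalized ones of \cite{opr}.
\item Solving from $\tau=\infty$ around a high order approximation is the method of \cite{nrt,fl}.
\item Interpolating against an energy whose growth rate does not depend on its order is the method of \cite{rs2,frs}. The transported frame is that of \cite{frs}.
\item Hyperbolicity through harmonic slicing and the momentum constraint goes back to \cite{cbr,ay}. The one-form $Z$ below is modelled on \cite{z4}. In \cite{bo} a particular harmonic function, the scalar field, defines the foliation near a big bang.
\item Improved decay of off-diagonal components in an eigenframe is central in \cite{fl,fg1}.
\end{itemize}
There are two main new points. First, our reduced system scatters even when the constraints fail, so we can work on open subsets of a Fr\'echet space. Second, decay in the interaction picture is a statement about an explicit function on a finite-dimensional jet space. There one can interpolate across the set where exponents coincide (Lemma \ref{lem:gap}). No solution is ever diagonalized.

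\section{Preliminaries}

\emph{Norms.}
The manifold $M$ carries a reference metric. Vector bundles carry fixed inner products and metric connections $D$. We write $|\cdot|_k$ for the $C^k$ norm and $\|\cdot\|_s$ for the $H^s$ norm. For a time-dependent section, $\Oh(e^{\kappa\tau})$ means a bound in every $C^k$. We use Sobolev embedding and the inequalities \cite[Chapter 13]{ta}
\begin{equation}\label{eq:interp}
|X|_j\leq c|X|_0^{1-j/k}|X|_k^{j/k}\quad(j\leq k),\qquad
\|D^iX\otimes D^jX\|_0\leq c|X|_0\|X\|_{i+j}.
\end{equation}

\emph{Local theory.}
For a smooth quasilinear symmetric hyperbolic system on a closed manifold, smooth data have a unique maximal smooth solution $u$. It continues, in either time direction, while $|u|_1$ stays bounded. The propagator between two times is defined on an open subset of $C^\infty$ and is continuous there. See \cite{ka} and \cite[Chapter 16]{ta}.

\emph{Smooth curves.}
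A subset of a Fr\'echet space is open if its preimage under every smooth curve is open. A map between open subsets of Fr\'echet spaces is smooth, meaning that all iterated directional derivatives exist and are jointly continuous, if it takes smooth curves to smooth curves. Smooth curves of sections over $M$ are the same as smooth sections over $\mathbb R\times M$. See \cite[Sections 3, 4, 30]{km}.

\emph{Operators and rates.}
Let $\widetilde O$ be an open subset of a vector bundle over $M$. An \emph{operator} on $\widetilde O$ is a family $Q_\tau$, $\tau\geq0$, of nonlinear differential operators acting on sections $X$ with values in $\widetilde O$. We require that, in local trivializations, $Q_\tau(X)$ is a polynomial in the derivatives of $X$ of positive order, with coefficients that are smooth functions of $(\tau,x,X)$. Let $\ell$ bound the total number of derivatives in a monomial.

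\begin{definition}[Rate]
An operator has \emph{rate $\kappa$} on a compact set $C\subset\widetilde O$ if its coefficients, and each of their derivatives in $(x,X)$, are $\Oh(e^{\kappa\tau})$ uniformly on $C$. It is \emph{moderate} if it has some rate on each compact set. It \emph{decays} on an open set $O\subset\widetilde O$ if it has a negative rate on each compact subset of $O$.
\end{definition}

The point is that $\kappa$ does not depend on the order of the derivative. If $Q$ has rate $\kappa$ on $C$, and $X$, $X'$ take values in $C$, then
\begin{align}
|Q_\tau(X)|_k&\leq c_ke^{\kappa\tau}(1+|X|_{k+\ell}),\label{eq:tame}\\
|Q_\tau(X)-Q_\tau(X')|_k&\leq c_k'e^{\kappa\tau}|X-X'|_{k+\ell}.\label{eq:lip}
\end{align}
The first follows from the chain rule and \eqref{eq:interp}, because $|X|_0$ is bounded. Its constant does not depend on $X$. The second is the mean value theorem. It assumes that $C$ is fiberwise convex, and $c_k'$ depends on a bound for $|X|_{k+\ell}+|X'|_{k+\ell}$.

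\section{An abstract scattering theorem}\label{sec:abstract}

The Einstein equations do not appear in this section. We study an equation with two descriptions. In one the right hand side decays but loses derivatives. The other is symmetric hyperbolic but allows exponential growth.

Let $V$, $W$ be vector bundles over $M$, and let $O\subset\widetilde O\subset V$ be open. The two descriptions are
\begin{align}
\p_\tau X&=F_\tau(X),\label{eq:X}\\
\p_\tau u&=G_\tau(u)=(1+\tau)^{-1}A(u)\cdot Du+L_\tau u+B_\tau(u,u),\label{eq:u}
\end{align}
where $X$ has values in $\widetilde O$ and $u$ is a section of $W$. We assume:
\begin{enumerate}[({a}1),leftmargin=11mm]
\item\label{a1} $A:W\to TM\otimes\Sym(W)$ is a linear bundle map. The bundle maps $L_\tau$ and $B_\tau$ are linear and symmetric bilinear, respectively. They are smooth in $(\tau,x)$ and bounded in every $C^k(M)$ uniformly in $\tau$.
\item\label{a2} $F$ and $U$ are operators on $\widetilde O$ with values in $V$ and $W$. There is a linear bundle map $\iota:V\to W$ with $A\circ\iota=0$ such that $F$ and $U-\iota$ decay on $O$.
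\item\label{a3} $R$ is a moderate operator on all of $W$, and $R_\tau(U_\tau(X))=X$.
\item\label{a4} $(\p_\tau U_\tau)(X)+U_\tau'(X)F_\tau(X)=G_\tau(U_\tau(X))$ for all $X$. Here $U'_\tau$ is the linearization.
\item\label{a5} Suppose $u$ solves \eqref{eq:u} on an interval and is in the image of $U_\tau$ at one time. Then $X=R_\tau(u)$ has values in $\widetilde O$, solves \eqref{eq:X}, and satisfies $u=U_\tau(X)$.
\end{enumerate}
By \ref{a3}--\ref{a5}, equation \eqref{eq:X} inherits the local theory of \eqref{eq:u}. We say that a solution \emph{scatters} if it converges in $C^\infty$, as $\tau\to\infty$, to a section with values in $O$. We use one $\ell$ for $F$, $U$ and $R$.

\begin{theorem}[Abstract scattering]\label{thm:abs}
Assume \ref{a1}--\ref{a5}.
\begin{enumerate}[i)]
\item Every smooth $X_\infty$ with values in $O$ is the limit of a solution on some $[T,\infty)$. Two such solutions agree where both are defined.
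\item For all $\sigma,b>0$ there is an integer $k$ with the following property. Let $C\subset O$ be compact, with a compact neighborhood in $O$ on which $|\iota|\leq b$ and on which $F$ and $U-\iota$ have rate $-\sigma$. For every $\Lambda$ there is a $T$ such that, if $\tau_0\geq T$, if $X_0$ is smooth with values in $C$, and if $|X_0|_k\leq\Lambda$, then the solution with $X(\tau_0)=X_0$ exists on $[\tau_0,\infty)$ and scatters.
\item For the scattering solutions on $[0,\infty)$, the limits $X_\infty$ form an open subset of $C^\infty(M,V)$, and so do the initial values $X(0)$. The map $X_\infty\mapsto X(0)$ is a diffeomorphism between these sets. In a smooth one-parameter family, the convergence is exponential and locally uniform in the parameter, together with all derivatives in $x$ and in the parameter.
\end{enumerate}
\end{theorem}

The proof uses an energy estimate whose growth rate does not depend on the Sobolev index.

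\begin{lemma}[Energy estimate]\label{lem:energy}
For every $b>0$ there is a $\kappa>0$ with the following property. Let $\sigma,\Lambda>0$. On an interval $I\subset[\Lambda,\infty)$ suppose that $\p_\tau u=G_\tau(u)$ and $\p_\tau\bar u=G_\tau(\bar u)+\rho$, with
\[
|u|_0,|\bar u|_0\leq b,\qquad |u|_2,|\bar u|_2\leq\Lambda,\qquad |A(u)|_1\leq\Lambda e^{-\sigma\tau}.
\]
Then $\omega=u-\bar u$ satisfies, for all integers $s\geq0$ and all $\tau,\tau_0\in I$,
\[
\|\omega(\tau)\|_s\leq c_se^{\kappa|\tau-\tau_0|}\|\omega(\tau_0)\|_s
+c_s\Big|\int_{\tau_0}^\tau e^{\kappa|\tau-t|}\|\rho(t)\|_s\,dt\Big| .
\]
The constant $c_s$ depends only on $s$, $b$, $\sigma$, $\Lambda$ and $\sup_I|\bar u|_{s+1}$.
\end{lemma}

\begin{proof}
The difference solves
\[
\p_\tau\omega=(1+\tau)^{-1}\big(A(u)\cdot D\omega+A(\omega)\cdot D\bar u\big)+L_\tau\omega+B_\tau(2\bar u+\omega,\omega)-\rho .
\]
Apply $D^j$, $j\leq s$, and pair with $D^j\omega$ in $L^2$. Where $A(u)$ receives two or more derivatives, substitute $u=\bar u+\omega$. Apart from $D^j\rho$, there are three kinds of contributions to $|\frac d{d\tau}\|D^j\omega\|_0|$.
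\begin{itemize}
\item The principal term, and the terms with exactly one derivative on $A(u)$. After integration by parts, which uses the symmetry of $A$, they contribute at most $c_je^{-\sigma\tau}\|D^j\omega\|_0$.
\item The other terms that contain $D^j\omega$. They occur with coefficient at most $2$ and are among
\[
\frac{A(D^j\omega)\cdot D\bar u}{1+\tau},\quad\frac{A(D^j\omega)\cdot D\omega}{1+\tau},\quad L_\tau D^j\omega,\quad B_\tau(\bar u,D^j\omega),\quad B_\tau(\omega,D^j\omega).
\]
Since $\tau\geq\Lambda$, they contribute at most $\kappa_0\|D^j\omega\|_0$, where $\kappa_0$ depends only on $b$.
\item The rest, including curvature terms from commuting derivatives. These are linear in $\omega$ of order less than $j$, or bilinear in $D^i\omega$, $D^{i'}\omega$ with $i,i'<j$ and $i+i'\leq j+1$. The bilinear ones are bounded in $L^2$ by $c_j|\omega|_2\|\omega\|_{j-1}$. This is clear if $\min(i,i')\leq2$, and otherwise follows from \eqref{eq:interp} applied to $D^2\omega$. So the rest contributes at most $c_j\|\omega\|_{j-1}$. It is absent for $j=0$.
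\end{itemize}
Set $\mathcal N=\sum_{j\leq s}\epsilon^j\|D^j\omega\|_0$. If $\epsilon>0$ is small in terms of the $c_j$, then
\[
|\mathcal N'|\leq(\kappa_0+1+ce^{-\sigma\tau})\mathcal N+c\|\rho\|_s .
\]
Gronwall's inequality gives the claim with $\kappa=\kappa_0+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abs} i), uniqueness]
Let $C\subset O$ be a bundle of closed balls of fixed radius centered at $X_\infty$. Let $-\sigma<0$ be a rate for $F$ and $U-\iota$ on $C$. Two solutions with limit $X_\infty$ satisfy
\[
X(\tau)-X'(\tau)=-\int_\tau^\infty\big(F_t(X)-F_t(X')\big)\,dt .
\]
By \eqref{eq:lip} and induction, $X-X'=\Oh(e^{-r\sigma\tau})$ for every $r$. The same then holds for $U_\tau(X)-U_\tau(X')$. By \ref{a2} and \eqref{eq:tame}, Lemma \ref{lem:energy} applies to these two solutions of \eqref{eq:u} at late times. Take $s=0$ and let $\tau_0\to\infty$. This gives $X=X'$ at late times, and local uniqueness does the rest.
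\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abs} i), existence]
Keep $C$ and $\sigma$. Define
\[
X^0=X_\infty,\qquad X^{r+1}(\tau)=X_\infty-\int_\tau^\infty F_t(X^r)\,dt .
\]
By \eqref{eq:tame}, \eqref{eq:lip} and induction, each $X^r$ is defined for large $\tau$, and $X^{r+1}-X^r=\Oh(e^{-(r+1)\sigma\tau})$.

Let $b=|\iota X_\infty|_0+2$. Take $\kappa$ from Lemma \ref{lem:energy}, and enlarge it to be a rate for $R$ on $\{|u|\leq b\}$. Fix $r$ with $r\sigma\geq2\kappa+2\sigma$, and put $\bar u=U_\tau(X^r)$. Then $\bar u=\iota X_\infty+\Oh(e^{-\sigma\tau})$. By \ref{a4},
\[
\rho=\p_\tau\bar u-G_\tau(\bar u)=U_\tau'(X^r)\big(F_\tau(X^{r-1})-F_\tau(X^r)\big)=\Oh(e^{-r\sigma\tau}).
\]
For $\tau_1>T$, solve \eqref{eq:u} backwards from $u(\tau_1)=\bar u(\tau_1)$. Make the bootstrap assumption $|u-\bar u|_2\leq e^{-\sigma\tau}$ on a subinterval of $[T,\tau_1]$ that contains $\tau_1$. Since $A\circ\iota=0$, Lemma \ref{lem:energy} applies if $T$ is large, and gives
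\[
\|u-\bar u\|_s\leq c_se^{-r\sigma\tau}\qquad\text{for all }s .
\]
The constants do not depend on $\tau_1$, and do not increase with $T$. Since $r\geq2$, this improves the bootstrap assumption for large $T$. Hence $u$ exists on $[T,\tau_1]$. By \eqref{eq:lip},
\[
R_\tau(u)-X^r=R_\tau(u)-R_\tau(\bar u)=\Oh(e^{-\sigma\tau})
\]
uniformly in $\tau_1$. By \ref{a5}, $R_\tau(u)$ solves \eqref{eq:X}. It has values in $C$ if $T$ is large. The equation bounds its time derivatives. By Arzel\`a--Ascoli, a subsequence with $\tau_1\to\infty$ converges smoothly on compact sets to a solution $X=X_\infty+\Oh(e^{-\sigma\tau})$ on $[T,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abs} ii)]
Take $\kappa$ from Lemma \ref{lem:energy} for $b+1$, and enlarge it to be a rate for $R$ on $\{|u|\leq b+1\}$. Fix an integer $r\geq4\kappa/\sigma$ and set
\[
k=r(2\ell+2)+2\ell+n .
\]
This depends only on $\sigma$ and $b$. Choose $0<\epsilon\leq1$ so that the fiberwise $\epsilon$-neighborhood of $C$ lies in the given neighborhood. Make the bootstrap assumption $|X-X_0|_{\ell+2}\leq\epsilon$. The constants below do not depend on $\tau_0$ or $X_0$.

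By \eqref{eq:tame}, $u=U_\tau(X)$ satisfies $|u-\iota X|_2\leq ce^{-\sigma\tau}$. So for large $T$, Lemma \ref{lem:energy} applies with $\bar u=0$ and $\rho=0$. It gives $\|u\|_s\leq c_se^{\kappa\tau}(1+|X_0|_{s+\ell})$. By Sobolev embedding and \eqref{eq:tame} for $R$,
\[
|X|_j\leq c_je^{2\kappa\tau}(1+|X_0|_{j+2\ell+n})\qquad\text{for all }j .
\]
Since $|X|_0$ is bounded, \eqref{eq:interp} gives $|X|_{j+\ell}\leq c|X|_{r(j+\ell)}^{1/r}$. Now \eqref{eq:tame} for $F$ yields
\begin{equation}\label{eq:integrable}
|\p_\tau X|_j\leq c_je^{-\sigma\tau/2}\big(1+|X_0|_{r(j+\ell)+2\ell+n}\big)\qquad\text{for all }j .
\end{equation}
For $j=\ell+2$ we get $|X-X_0|_{\ell+2}\leq ce^{-\sigma T/2}(1+\Lambda)$, which improves the bootstrap assumption if $T$ is large. The solution is global because $|u|_1$ stays bounded. It converges in every $C^j$ by \eqref{eq:integrable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abs} iii)]
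The map is a bijection by i) and local uniqueness. Given a scattering solution, apply ii) to a compact neighborhood $C$ of the image of $X_\infty$, with $\Lambda=|X_\infty|_k+1$. For large $\tau_0$, the hypotheses of ii) hold on a neighborhood of $X(\tau_0)$. By continuity of the propagator, the initial values form an open set.

For the rest we treat a parameter as a space variable. The hypotheses \ref{a1}--\ref{a5} persist when the system is pulled back to $M\times S^1$, so everything proved so far holds there too. Given a smooth curve $s\mapsto X^{(s)}$ of sections, consider the section
\[
\widehat X_\epsilon(x,t)=X^{(\epsilon\sin t)}(x),\qquad (x,t)\in M\times S^1 .
\]
As $\epsilon\to0$ it converges in $C^\infty$ to the pullback of $X^{(0)}$.

Suppose $X^{(0)}$ is the initial value of a scattering solution. By openness on $M\times S^1$, so is $\widehat X_\epsilon$ for small $\epsilon$. Its limit is smooth on $M\times S^1$, and is attained exponentially by \eqref{eq:tame}. Thus $X(0)\mapsto X_\infty$ takes smooth curves to smooth curves, and the last claim of iii) holds. The same argument shows that the finite time propagators are smooth.

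Suppose instead that $X^{(0)}$ is the limit of a scattering solution on $[0,\infty)$. For small $\epsilon$, part i) gives a smooth solution on $[T,\infty)\times M\times S^1$ with limit $\widehat X_\epsilon$. By uniqueness, its value at $\tau=T$, $t=0$ lies in the open domain of the propagator from $T$ to $0$. So for small $s$, the solution with limit $X^{(s)}$ extends to $\tau=0$, and its initial value is smooth in $s$. As the curve was arbitrary, the limits form an open set and $X_\infty\mapsto X(0)$ is smooth.
\end{proof}

\section{A symmetric hyperbolic formulation in harmonic time}\label{sec:hyp}

\subsection{The reduced system}

Let $\nabla$ be the Levi-Civita connection of $h$, and let $\sharp$ raise an index with $h$. We adjoin a one-form $Z$ to the state, and write $(\Lie_Zh)_{ij}=\nabla_iZ_j+\nabla_jZ_i$. The reduced system is
\begin{subequations}\label{eq:red}
\begin{gather}
\p_\tau h=-2hK,\qquad\p_\tau\nu=-\theta,\qquad\p_\tau\phi=\psi,\qquad\p_\tau Z=J,\label{eq:red1}\\
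\p_\tau K=N^2\big(\Ric_h-\nabla d\nu-d\nu\otimes d\nu-2\,d\phi\otimes d\phi+\Lie_Zh\big)^\sharp,\label{eq:red2}\\
\p_\tau\psi=N\dv_h(N\,d\phi).\label{eq:red3}
\end{gather}
\end{subequations}
By \eqref{eq:red1}, $\sqrt{\det h}/N$ does not depend on $\tau$. Hence $\Box_g\tau=0$, and \eqref{eq:red3} says $\Box_g\phi=0$. Put $\mathcal E=\Ric_g-2\,d\phi\otimes d\phi$ and $\mathcal G=\mathcal E-\frac12(\tr_g\mathcal E)g$. The Gauss and Codazzi equations give the first two of the identities
\begin{equation}\label{eq:adm}
\mathcal G_{00}=\tfrac12H,\qquad\mathcal G_{0i}=-J_i,\qquad\mathcal E_{ij}=-(\Lie_Zh)_{ij}.
\end{equation}
By the ADM evolution identity, the third is equivalent to \eqref{eq:red2}. Therefore the solutions of \eqref{eq:esf}, \eqref{eq:gauge} are exactly the solutions of \eqref{eq:red} with $Z=J=H=0$.

\subsection{Frames and first order variables}

Let $\T$ be a copy of $TM$, with the reference metric and its connection $D$. Indices $a,b,c,\dots$ refer to a local orthonormal basis $t_a$ of $\T$, and repeated ones are summed. A \emph{framed state} is a section
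\[
Y=(E,K,\nu,\phi,\psi,z)\quad\text{of}\quad V=\mathrm{Hom}(\T,TM)\oplus\Sym(\T)\oplus\mathbb R^3\oplus\T^*
\]
with values in $\widetilde O=\{E\text{ invertible}\}$. Let $O\subset\widetilde O$ be the set where $m(K)>0$. Since $E$ is a bundle map, $M$ need not be parallelizable.

Write $E_a=Et_a$ and $\hat E=N^{-1}E$. A framed state determines $\pi(Y)=(h,K,\nu,\phi,\psi,Z)$ as follows: $h$ makes $\hat E$ an isometry, $K$ is transferred to $TM$ by $E$, and $Z(E_a)=z_a$. The fibers of $\pi$ are the orbits of the orthogonal bundle automorphisms of $\T$. Choosing $E$ symmetric and positive gives a smooth pointwise right inverse $\varsigma$ of $\pi$.

The \emph{framed system} is \eqref{eq:red} with the equation for $h$ replaced by
\begin{equation}\label{eq:frame}
\p_\tau E=-EP,\qquad\text{equivalently}\qquad\p_\tau\hat E=\hat EK .
\end{equation}
This implies $\p_\tau h=-2hK$, and makes the transfer of $K$ commute with $\p_\tau$. A solution of \eqref{eq:red} lifts uniquely to the framed system once $E$ is chosen at one time. Orthogonal automorphisms that do not depend on $\tau$ are symmetries.

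Write $D_a=D_{E_a}$, and define the tensors
\[
\Gamma_{abc}=h(\nabla_{E_a}\hat E_b,\hat E_c)-\langle D_at_b,t_c\rangle,\qquad v_a=E_a\nu,\qquad w_a=E_a\phi .
\]
Note that $\Gamma_{abc}=-\Gamma_{acb}$. The first order unknown is
\begin{equation}\label{eq:defu}
u=\big(K,\ \psi,\ (1+\tau)E,\ \Gamma,\ v,\ w,\ z,\ e^{-\tau}\nu,\ e^{-\tau}\phi\big).
\end{equation}
Let $W$ be the bundle of all such tuples, with independent entries.

\begin{lemma}[Symmetric hyperbolic system]\label{lem:hyp}
There is a system \eqref{eq:u} on $W$ that satisfies \ref{a1}, in which $A(u)$ depends only on the entry $(1+\tau)E$, such that:
\begin{itemize}
\item If $Y$ satisfies the framed system at some time, then \eqref{eq:defu} satisfies \eqref{eq:u} at that time.
\item If a solution of \eqref{eq:u} comes from a framed state at one time, then it comes from a solution of the framed system at all times.
\end{itemize}
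\end{lemma}

\begin{proof}
Let $\xi$ be a vector field independent of $\tau$. By \eqref{eq:frame} and the formula for the variation of a Levi-Civita connection,
\[
\p_\tau\,h(\nabla_\xi\hat E_b,\hat E_c)=h\big((\nabla_{\hat E_c}K)\xi,\hat E_b\big)-h\big((\nabla_{\hat E_b}K)\xi,\hat E_c\big).
\]
Abbreviate $\nabla_cK_{ab}=D_cK_{ab}-\Gamma_{cad}K_{db}-\Gamma_{cbd}K_{ad}$. Using only the equations for $E$, $\nu$ and $\phi$, we obtain
\begin{equation}\label{eq:kin}
\begin{gathered}
\p_\tau\Gamma_{abc}=-P_{ad}\Gamma_{dbc}+\nabla_cK_{ab}-\nabla_bK_{ac},\\
\p_\tau v_a=-P_{ab}v_b-D_a\theta,\qquad
\p_\tau w_a=-P_{ab}w_b+D_a\psi .
\end{gathered}
\end{equation}
The equation for $Z$ becomes
\begin{equation}\label{eq:z}
\p_\tau z_a=-P_{ab}z_b+J_a,\qquad J_a=J(E_a)=\nabla_bK_{ab}-D_a\theta+P_{ab}v_b+2\psi w_a .
\end{equation}
For a one-form $\zeta$ with $\zeta_a=\zeta(E_a)$ we have
\begin{equation}\label{eq:hess}
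(\nabla\zeta)(E_a,E_b)=D_a\zeta_b-v_a\zeta_b-\Gamma_{abc}\zeta_c .
\end{equation}
The structure equations give
\begin{equation}\label{eq:riem}
h\big(\mathrm{Riem}_h(E_d,E_a)\hat E_b,\hat E_c\big)=D_d\Gamma_{abc}-D_a\Gamma_{dbc}+\cdots .
\end{equation}
Here and in the next display, dots denote a fixed quadratic form in $(E,\Gamma,v,w,z)$. The entry $E$ occurs in it through the curvature of $D$. With $\gamma_b=2z_b-v_b-\Gamma_{cbc}$, equations \eqref{eq:red2} and \eqref{eq:red3} therefore read
\begin{equation}\label{eq:dyn}
\p_\tau K_{ab}=D_c\Gamma_{(ab)c}+D_{(a}\gamma_{b)}+\cdots,\qquad\p_\tau\psi=D_aw_a+\cdots .
\end{equation}
Our system consists of \eqref{eq:kin}, \eqref{eq:z}, \eqref{eq:dyn} and the equations for $E$, $\nu$, $\phi$. In the variables \eqref{eq:defu} it has the form \eqref{eq:u}.

To see that it is symmetric, replace $(v,z)$ by $(\gamma,\gamma')$, where $\gamma'_b=z_b-\Gamma_{cbc}$. This is an invertible linear change on $W$. Modulo terms without derivatives,
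\[
\p_\tau\Gamma_{abc}=D_cK_{ab}-D_bK_{ac},\qquad\p_\tau\gamma_b=D_cK_{bc},\qquad\p_\tau\gamma'_b=0,\qquad\p_\tau w_a=D_a\psi .
\]
Together with \eqref{eq:dyn}, this principal part is symmetric for the inner product
\[
|K|^2+\tfrac12|\Gamma|^2+|\gamma|^2+|\gamma'|^2+\psi^2+|w|^2+\text{(squares of the other entries)}.
\]

The first bullet holds by construction. For the second, read off $Y$ from the entries of $u$. The map $E$ stays invertible by \eqref{eq:frame}. The tensors $\Gamma$, $v$, $w$ computed from $Y$ satisfy \eqref{eq:kin}, and so do the corresponding entries of $u$. For given $E$, $K$, $\psi$, these are linear ordinary differential equations. So the two agree at all times, and then \eqref{eq:z} and \eqref{eq:dyn} are the remaining equations of the framed system.
\end{proof}

\section{The interaction picture}\label{sec:int}

\subsection{The free flow}

The infinitesimal version of \eqref{eq:repar} is the vector field
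\[
\gen_{\alpha,\beta}(\y)=(-2\beta hK,\ \alpha K,\ \alpha-\beta\theta,\ \beta\psi,\ \alpha\psi),
\]
where now $\alpha$ and $\beta$ are arbitrary functions. In coordinates,
\[
J_i=\p_jK^j_i+K^j_i\,\p_j\log(\sqrt{\det h}/N)-\tfrac12\tr(Kh^{-1}\p_ih)-\p_i\theta+\theta\,\p_i\nu+2\psi\,\p_i\phi .
\]
Under $\delta h=-2\beta hK$, the term $\tr(Kh^{-1}\p_ih)$ varies by $-2\tr(K\p_i(\beta K))$. It follows that along $\gen_{\alpha,\beta}$,
\begin{equation}\label{eq:varJ}
\delta H_0=2\alpha H_0,\qquad\delta J=\alpha J-\tfrac12\beta\,dH_0-H_0\,d\beta .
\end{equation}
In particular, \eqref{eq:repar} preserves $\CC_\infty$, and
\begin{equation}\label{eq:freeJ}
J(\Psi_\tau\y)=J(\y)-\tfrac12\tau\,dH_0(\y).
\end{equation}
Extend $\Psi$ to framed states by
\[
E\mapsto Ee^{-\tau P},\qquad Z\mapsto Z+\tau J-\tfrac14\tau^2dH_0 .
\]
By \eqref{eq:freeJ}, this is the flow of the framed system with the right hand sides of \eqref{eq:red2} and \eqref{eq:red3} set to zero. The interaction picture variable is
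\[
X=\Psi_{-\tau}Y=(\mathring E,K,\mathring\nu,\mathring\phi,\psi,\mathring z).
\]
In terms of the entries of $u$, with $J_b$ as in \eqref{eq:z},
\begin{equation}\label{eq:R}
\begin{gathered}
\mathring E=Ee^{\tau P},\qquad\mathring\nu=\nu+\tau\theta,\qquad\mathring\phi=\phi-\tau\psi,\\
\mathring z_a=(e^{\tau P})_{ab}\big(z_b-\tau J_b-\tfrac14\tau^2D_bH_0\big).
\end{gathered}
\end{equation}
Consider a variation of $Y$ in which only $K$ and $\psi$ vary. The induced variation of $X$ consists of $\delta K$, $\delta\psi$ and
\begin{equation}\label{eq:induced}
\begin{gathered}
\delta\mathring E=\mathring E\int_0^\tau e^{-sP}(\tr\delta K-\delta K)e^{sP}\,ds,\qquad
\delta\mathring\nu=\tau\tr\delta K,\qquad\delta\mathring\phi=-\tau\,\delta\psi,\\
\delta\mathring Z=-\tau\,\delta(J(X))+\tfrac14\tau^2\,d\,\delta(H_0(X)),
\end{gathered}
\end{equation}
where $\mathring z=\mathring Z\circ\mathring E$. The framed system is therefore $\p_\tau X=F_\tau(X)$, where $F$ is the variation induced by the right hand sides of \eqref{eq:red2} and \eqref{eq:red3} at $Y=\Psi_\tau X$.

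We regard $E$, $\Gamma$, $v$, $w$, $z$ and $F$ as operators applied to $X$. They are moderate on $\widetilde O$. Indeed, $\tau$ enters only through polynomials, the integral in \eqref{eq:induced}, and a bounded number of factors $e^{sP}$ with $|s|\leq\tau$. The $j$-th derivative of $e^{sP}$ with respect to $K$ is at most $c_j|s|^je^{|s||P|}$.

\subsection{Decay}

The first lemma reduces decay to a pointwise bound that may degenerate where exponents coincide.

\begin{lemma}[Removal of the gap]\label{lem:gap}
Let $Q$ be a moderate operator on $\widetilde O$, viewed as a function of $\tau$ and of a finite jet of $X$. Suppose that for every compact set of jets over $O$ there is a $c$ such that
\begin{equation}\label{eq:gap}
|Q|\leq c\,(1+\tau)^c\,\varepsilon^{-c}\,e^{-m(K)\tau}
\end{equation}
whenever $0<\varepsilon\leq1$ and the eigenvalues of $K$ at the base point are at least $\varepsilon$ apart. Then on every compact $C\subset O$, the operator $Q$ has rate $-\sigma$ for every $0<\sigma<\min_Cm(K)$.
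\end{lemma}

\begin{proof}
Work in a local trivialization, and choose $\sigma<\sigma_1<\sigma_2<\min_Cm(K)$. Consider bounded sets of jets over a neighborhood of $C$ on which $m(K)>\sigma_2$, and let $\kappa\geq0$ be a rate for $Q$ there.

Given a jet $\xi$, diagonalize $K$ at the base point with eigenvalues in increasing order. Let $\xi_t$ be the jet in which the value of $K$ is replaced by $K+t\,\mathrm{diag}(1,\dots,n)$, all other jet coordinates being unchanged. For $t>0$ its eigenvalues are at least $t$ apart. The $l$-th finite difference satisfies
\[
\Big|\sum_{j=0}^l(-1)^j\binom lj Q(\tau,\xi_{j\varepsilon})\Big|\leq c_l\,\varepsilon^le^{\kappa\tau}
\]
when $l\varepsilon$ is small. Apply \eqref{eq:gap} to the terms with $j\geq1$. This gives
\[
|Q(\tau,\xi)|\leq c_l(1+\tau)^c\varepsilon^{-c}e^{-\sigma_2\tau}+c_l\,\varepsilon^le^{\kappa\tau},
\]
where $c$ and $\kappa$ do not depend on $l$. Take $\varepsilon=e^{-\eta\tau}$ with $0<c\eta<\sigma_2-\sigma_1$, and then $l$ with $l\eta\geq\kappa+\sigma_1$. We get $|Q|\leq c'e^{-\sigma_1\tau}$ on bounded sets of jets over a smaller neighborhood of $C$.

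Now use the first inequality of \eqref{eq:interp} on small balls in the jet space. A derivative of $Q$ of order $j$ is bounded by a constant times
\[
\exp\big((-(1-j/l)\sigma_1+j\kappa/l)\tau\big)
\]
for every $l>j$. For large $l$ this is at most $e^{-\sigma\tau}$. The coefficients of the polynomial $Q$, and their derivatives in $(x,X)$, are constant multiples of such derivatives.
\end{proof}

Next we describe the variations to which this will be applied. Given a local orthonormal basis of $\T$, define $c_{ij}^k=-c_{ji}^k$ by
\[
[E_i,E_j]-v_iE_j+v_jE_i=c_{ij}^kE_k .
\]
The Koszul formula reads $h(\nabla_{E_a}\hat E_b,\hat E_c)=\frac12(c_{ab}^c-c_{bc}^a+c_{ca}^b)$. Let $\zeta$ be an auxiliary one-form on $M$, treated as a further argument of our operators.

\begin{definition}[Quadratic pair]
A \emph{factor} is $c_{ij}^k$, or one of $v_i$, $w_i$, $z_i$, $\zeta(E_i)$, or the derivation $E_i$. A \emph{term} is a product of two factors, not both derivations, in which a derivation acts on the other factor. A pair $(\delta K,\delta\psi)$ with $\delta K$ symmetric is \emph{quadratic} if, in every local orthonormal basis, it is given by a fixed linear combination of terms. In $\delta K_{ab}$ the indices $a$ and $b$ must occur once in each term. All other indices are summed in pairs.
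\end{definition}

By the Koszul formula, the structure equations and \eqref{eq:hess}, the right hand sides of \eqref{eq:red2} and \eqref{eq:red3} form a quadratic pair.

\begin{lemma}[Decay]\label{lem:decay}
Let $C\subset O$ be compact and $0<\sigma<\min_Cm(K)$. Then $E$, $\Gamma$, $v$, $w$, $z$ have rate $-\sigma$ on $C$. So does the variation of $X$ induced by any quadratic pair. In particular, $F$ has rate $-\sigma$ on $C$.
\end{lemma}

\begin{proof}
We verify \eqref{eq:gap}. Represent the jet by a polynomial section, and assume the eigenvalues of $K$ at the base point are at least $\varepsilon$ apart. Near that point there is a smooth orthonormal eigenbasis of $K$. Write the eigenprojections as Cauchy integrals over circles of radius $\varepsilon/2$. This shows that the basis can be chosen so that its $j$-th derivatives, and those of the eigenvalues, are bounded by $c\varepsilon^{-j}$ at the base point. We compute in this basis, with no summation convention.

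Call a function \emph{harmless} if it is a polynomial in $\tau$ of bounded degree, whose coefficients and their first derivatives are bounded by $c\varepsilon^{-c}$ at the base point. Put $\lambda_i=e^{-\tau q_i}$, so that $E_i=\lambda_i\mathring E_i$. The components of $d\nu$, $d\phi$, $Z$, $\zeta$ and $d\log\lambda_i$ are harmless. Therefore:
\begin{itemize}
\item A factor with one index $i$ is $\lambda_i$ times a harmless function, or $\lambda_i\mathring E_i$.
\item The factor $c_{ij}^k$ is $\lambda_i\lambda_j/\lambda_k$ times a harmless function, and it vanishes if $i=j$.
\end{itemize}
We call $\lambda_i$ and $\lambda_i\lambda_j/\lambda_k$ the weights of these factors. Since $q_i+q_j-q_k=\theta-p_i-p_j+p_k$,
\begin{equation}\label{eq:weights}
\lambda_i\leq e^{-m(K)\tau},\qquad\lambda_i\lambda_j/\lambda_k\leq e^{-m(K)\tau}\quad(i\neq j).
\end{equation}
This proves \eqref{eq:gap} for $E$, $\Gamma$, $v$, $w$, $z$, and for $\delta K$, $\delta\psi$, $\delta\mathring\nu$, $\delta\mathring\phi$.

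For $\delta\mathring E$ we must bound $e^{-s(q_a-q_b)}\delta K_{ab}$ for $0\leq s\leq\tau$. By monotonicity in $s$, it remains to bound $(\lambda_a/\lambda_b)\delta K_{ab}$. Consider a term of $\delta K_{ab}$, and let $\mu$ be the product of its two weights. If two indices of one $c_{ij}^k$ are contracted, that factor vanishes or has the weight of a one-index factor, and we count it as such. Then every summed index links the two factors. Write $\ast_i$ for a one-index factor. Up to the order of factors and of lower indices, the possible terms are:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c||c|c||c|c}
\text{term}&\sqrt{\mu\lambda_a/\lambda_b}&\text{term}&\sqrt{\mu\lambda_a/\lambda_b}&\text{term}&\sqrt{\mu\lambda_a/\lambda_b}\\\hline
\ast_a\ast_b&\lambda_a&\ast_ic_{bi}^a&\lambda_i&c_{ij}^ac_{ij}^b&\lambda_i\lambda_j/\lambda_b\\
\ast_ic_{ab}^i&\lambda_a&c_{ij}^ac_{bj}^i&\lambda_j&c_{aj}^ic_{ij}^b&\lambda_a\lambda_j/\lambda_b\\
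c_{aj}^ic_{bi}^j&\lambda_a&\ast_ic_{ai}^b&\lambda_a\lambda_i/\lambda_b&c_{aj}^ic_{bj}^i&\lambda_a\lambda_j/\lambda_i
\end{array}
\]
In each quotient in the table, the two indices of the numerator are the lower indices of a factor $c$ of that term. They are different unless the term vanishes. So \eqref{eq:weights} gives $\mu\lambda_a/\lambda_b\leq e^{-2m(K)\tau}$, which proves \eqref{eq:gap} for $\delta\mathring E$.

Lemma \ref{lem:gap} now gives the claimed rate for everything except $\delta\mathring z$. Since $J(X)$ and $H_0(X)$ do not involve $\mathring z$, formula \eqref{eq:induced} expresses $\delta\mathring z$ linearly in the other variations and their derivatives, with coefficients polynomial in $\tau$. The range of $\sigma$ is open, so these coefficients can be absorbed.
\end{proof}

\begin{lemma}[The abstract theorem applies]\label{lem:apply}
Let $U_\tau(X)$ be \eqref{eq:defu} at $Y=\Psi_\tau X$. Let $R_\tau$ be given by \eqref{eq:R}, and let $\iota X=(K,\psi,0,\dots,0)$. Then \ref{a1}--\ref{a5} hold. On a compact $C\subset O$, the operators $F$ and $U-\iota$ have rate $-\sigma$ whenever $0<\sigma<\min\{1,\min_Cm(K)\}$.
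\end{lemma}

\begin{proof}
Lemma \ref{lem:hyp} gives \ref{a1}, \ref{a4}, \ref{a5} and $A\circ\iota=0$. Lemma \ref{lem:decay} gives the rates, because $\nu$ and $\phi$ are affine in $\tau$. Formula \eqref{eq:R} does not contain $E^{-1}$, so it defines a moderate operator on all of $W$. This is \ref{a3}.
\end{proof}

By \eqref{eq:riem} and Lemma \ref{lem:decay}, the components of $N^2\mathrm{Riem}_h$ in the frame $\hat E$ also decay on $O$. So does $H-H_0$.

\section{Propagation of the constraints}

\begin{lemma}[Constraints]\label{lem:con}
For a scattering solution of the framed system, the following are equivalent:
\begin{enumerate}[1)]
\item $Z=J=H=0$ at one time.
\item $Z=J=H=0$ at all times.
\item The limit $X_\infty$ satisfies $Z=J=H_0=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Sigma=2\dv_hZ-(\Lie_Zh)^\sharp$. By \eqref{eq:adm}, $\mathcal G^i_j=\Sigma^i_j+\frac12N^{-2}H\delta^i_j$. Since $\Box_g\phi=0$, the Bianchi identity gives
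\[
|g|^{-1/2}\p_\mu\big(|g|^{1/2}\mathcal G^\mu_\lambda\big)=\tfrac12\mathcal G^{\mu\mu'}\p_\lambda g_{\mu\mu'} .
\]
Since $N^{-2}|g|^{1/2}$ does not depend on $\tau$, the time and space components are the first two of the equations
\begin{equation}\label{eq:prop}
\begin{gathered}
\p_\tau H=-2N\dv_h(NJ)+2N^2\tr(K\Sigma),\\
\p_\tau J=-\tfrac12dH-N\dv_h(N\Sigma),\qquad\p_\tau Z=J .
\end{gathered}
\end{equation}

\emph{Energy estimate.}
Along a scattering solution, $E$, $\Gamma$, $v$ and $K$ are bounded in every $C^k$. Write $\simeq$ for equality modulo terms linear in $z_a$, $D_az_b$, $J_a$ and $H$, with bounded coefficients. The commutators $[\p_\tau,D_a]z$ and $[D_a,D_b]z$ are such terms. By \eqref{eq:prop},
\begin{gather*}
\p_\tau z_a\simeq0,\qquad\p_\tau D_az_b\simeq D_aJ_b,\qquad\p_\tau H\simeq-2D_aJ_a,\\
\p_\tau J_b\simeq D_aD_az_b-D_b(\tfrac12H+D_az_a).
\end{gather*}
Put $\Theta=\frac12H+D_az_a$ and $\Xi_{ab}=D_az_b-\Theta\delta_{ab}$. Then
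\[
\p_\tau\Theta\simeq0,\qquad\p_\tau\Xi_{ab}\simeq D_aJ_b,\qquad\p_\tau J_b\simeq D_a\Xi_{ab}.
\]
The pair $(\Theta,\Xi)$ determines $H$ and $D_az_b$ linearly. So integration by parts shows that $\mathcal N=\|(z_a,J_a,\Theta,\Xi_{ab})\|_0^2$ satisfies $|\mathcal N'|\leq c\mathcal N$, with $c$ independent of $\tau$. Hence 1) and 2) are equivalent. Both hold if $Z$, $J$, $H$ decay faster than every exponential.

\emph{The limit.}
For some $\sigma>0$ we have $X-X_\infty=\Oh(e^{-\sigma\tau})$ and
\begin{gather*}
H(Y)=H_0(X)+\Oh(e^{-\sigma\tau}),\qquad J(Y)=J(X)-\tfrac12\tau\,dH_0(X),\\
Z=\mathring Z+\tau J(X)-\tfrac14\tau^2dH_0(X).
\end{gather*}
These relations are triangular. They show that 3) holds if and only if $H(Y)$, $J(Y)$ and $Z$ are $\Oh(e^{-r\tau})$ for some $r>0$. In particular, 2) implies 3).

\emph{Improving the decay.}
For a one-form $\zeta$, let $\delta_\zeta$ be the variation of $Y$ with $\delta K=N^2(\Lie_\zeta h)^\sharp$ and $\delta\psi=0$. From the definitions of $H_0$ and $J$,
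\[
2N^2\tr(K\Sigma)=\delta_ZH_0,\qquad-N\dv_h(N\Sigma)=\delta_Z(J(Y))=\delta_Z\big(J(X)-\tfrac12\tau\,dH_0(X)\big).
\]
This variation is a quadratic pair, linear in $\zeta$. By Lemma \ref{lem:decay}, after decreasing $\sigma$, both expressions are linear differential operators in $Z$ with coefficients $\Oh(e^{-\sigma\tau})$. The same holds for $J\mapsto N\dv_h(NJ)$, by \eqref{eq:hess}. Suppose that $H$, $J$, $Z$ are $\Oh(e^{-r\tau})$ with $r>0$. Integrate the three equations \eqref{eq:prop} from $\tau=\infty$, in the order written. This shows that $H$, then $J$, then $Z$ are $\Oh(e^{-(r+\sigma)\tau})$. Thus 3) implies decay faster than every exponential, and hence 2).
\end{proof}

\section{Big bang solutions and the scattering map}\label{sec:proof}

We first remove the frame. Let $\y(\tau)$ solve \eqref{eq:red}, where states now include $Z$. Suppose that $\Psi_{-\tau}\y(\tau)$ converges in $C^\infty$ to a state $\x$ with $m(K)>0$. The framed states $\varsigma(\Psi_{-\tau_0}\y(\tau_0))$ converge as $\tau_0\to\infty$, so Theorem \ref{thm:abs} ii) applies to them for large $\tau_0$. Thus $\y$ has a lift that scatters. After an orthogonal automorphism independent of $\tau$, the limit of the lift is $\varsigma(\x)$.

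Let $S_{\rm fr}:X_\infty\mapsto X(0)$ be the diffeomorphism of Theorem \ref{thm:abs} iii). It commutes with orthogonal automorphisms. Therefore
\[
\overline S=\pi\circ S_{\rm fr}\circ\varsigma
\]
is a diffeomorphism between open sets of tuples $(h,K,\nu,\phi,\psi,Z)$, with inverse $\pi\circ S_{\rm fr}^{-1}\circ\varsigma$.

\begin{proof}[Proof of Theorem \ref{thm:main} a), b), c)]
Regard $\x\in\CC_\infty$ as a tuple with $Z=0$. Theorem \ref{thm:abs} i) gives a solution of the framed system with limit $\varsigma(\x)$. It solves \eqref{eq:esf} by Lemma \ref{lem:con}. Uniqueness follows from the lifting argument above and Theorem \ref{thm:abs} i). The rate of convergence follows from the rate of $F$ in Lemma \ref{lem:decay}. This proves a).

By Lemma \ref{lem:con}, a tuple in the domain of $\overline S$ lies in $\CC_\infty$ if and only if its image lies in $\CC$. So $\UU$ and $\VV$ are the intersections of $\CC_\infty$ and $\CC$ with the domain and the image of $\overline S$, and $S$ is the restriction of $\overline S$. If $\y(\tau)$ has final data $\x$, then $\y(\tau+T)$ has final data $\Psi_T\x$. This proves b).

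Along a causal curve, proper time increases at most at rate $N=e^{\mathring\nu-\tau\theta}$, and $|dx/d\tau|\leq|E|$. Both decay exponentially. So proper time is finite, and the causal future of a point at time $\tau$ projects into a ball of radius $\Oh(e^{-\sigma\tau})$ in $M$. This is the statement about particle horizons.

For the curvature, use the unit normal and the frame $\hat E$. The Gauss and Codazzi equations and Lemma \ref{lem:decay} give
\[
N^2R_{abcd}=K_{ac}K_{bd}-K_{ad}K_{bc}+o(1),\qquad N^2R_{0abc}=o(1).
\]
Since $N^2\Ric_g(\hat E_a,\hat E_b)=2w_aw_b=o(1)$, we also get $N^2R_{0a0b}=(KP)_{ab}+o(1)$. Hence, uniformly on $M$,
\[
N^4\,|\mathrm{Riem}_g|_g^2\ \longrightarrow\ 4\sum_{i<j}p_i^2p_j^2+4\sum_ip_i^2q_i^2 ,
\]
where the eigenvalues are those of the final data. The limit is positive, because all $q_i>0$ and $K\neq0$. This proves c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:form}]
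Set $\tau_0=\min_M\log\vartheta$, $\theta=\tau_0^{-1}\log\vartheta$ and $N=\theta/\vartheta$. The data then define $\y\in\CC$ with $K=\theta\mathcal K$ and $\psi=-\theta\Phi_1$. By \eqref{eq:repar},
\[
\Psi_{-\tau_0}\y=(\mathcal H,\ \theta\mathcal K,\ \log\theta,\ \Phi_0,\ -\theta\Phi_1).
\]
Let $\sigma=\frac12\min\{1,m_0\}$ and $b=3$. Let $k'$ be the integer of Theorem \ref{thm:abs} ii), and set $k=k'+\ell+2$, with $\ell$ also valid for $H-H_0$.

The bound on $d\log\vartheta$ gives $|\theta-1|_k\leq c\Lambda/\tau_0$. So for large $\vartheta_0$ we have $1\leq\theta\leq2$ and $m(K)\geq m_0$. The displayed state is bounded in $C^k$ in terms of $\Lambda$, with values in a fixed compact set. Since $H=0$ and $H-H_0$ decays, \eqref{eq:tame} gives $|H_0|_{k'+1}\leq ce^{-\sigma\tau_0}$. This has two consequences for large $\vartheta_0$. First, $|K|^2+2\psi^2=\theta^2-H_0\leq5$. Second, with $Z=0$ and $J=0$, the remaining component $\mathring Z=-\frac14\tau_0^2dH_0$ has $C^{k'}$ norm at most $1$.

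Hence $X_0=\varsigma(\Psi_{-\tau_0}\y)$ satisfies the hypotheses of Theorem \ref{thm:abs} ii), with a compact set and a $C^{k'}$ bound that depend only on $m_0$ and $\Lambda$. For large $\vartheta_0$ the solution with $X(\tau_0)=X_0$ scatters. Its final data lie in $\CC_\infty$ by Lemma \ref{lem:con}. Translating $\tau$ gives $\y\in\VV$.
\end{proof}

\begin{remark}[Small frames]\label{rem:small}
In \cite{nrt}, existence on all of $[0,\infty)$ is achieved by multiplying the frame by a small constant. This works here too: if $(h,K,\nu,\phi,\psi)\in\CC_\infty$, then $(\lambda^{-2}h,K,\nu,\phi,\psi)\in\UU$ for small $\lambda>0$. Indeed, in the unscaled variable the equation becomes $\p_\tau X=\lambda^2F_\tau(X)$, and $E$, $\Gamma$, $v$, $w$, $z$ are multiplied by $\lambda$. Write $\lambda=e^{-\sigma T}$, and use the time $\tau'=\tau+T$, also in the weights in \eqref{eq:defu}. Near the given data, \ref{a1}--\ref{a5} then hold for $\tau'\geq T$, with rates and constants independent of $T$. The existence proof in Section \ref{sec:abstract} gives a solution for $\tau'\geq\max\{T,T_0\}$, with $T_0$ independent of $T$. It remains to take $T\geq T_0$.
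\end{remark}

\section{Change of the time function}

This section proves Theorem \ref{thm:main} d). We need two consequences of the preceding sections.

\begin{lemma}[Test fields and linearized solutions]\label{lem:lin}
Consider a scattering solution.
\begin{itemize}
\item Every smooth solution of $\Box_gf=0$ has limits $\alpha=\lim\p_\tau f$ and $\beta=\lim(f-\tau\p_\tau f)$, attained exponentially in $C^\infty$. Every smooth pair $(\alpha,\beta)$ occurs for exactly one $f$. This $f$ depends smoothly on $(\alpha,\beta)$ and on the final data.
\item For every solution $\delta\y$ of the linearization of \eqref{eq:red}, the limit of $d\Psi_{-\tau}(\delta\y)$ exists and determines $\delta\y$.
\end{itemize}
\end{lemma}

\begin{proof}
After translating $\tau$, the solution is defined on $[0,\infty)$. Adjoin $f$, $\p_\tau f$ and $E_af$ to the unknowns. Treat them exactly like $\phi$, $\psi$ and $w_a$, except that they do not enter the other equations. Lemma \ref{lem:apply} holds for this system with the same proof. So Theorem \ref{thm:abs} gives existence, uniqueness and smooth dependence. By openness, a small multiple of any solution $f$ has limits. By linearity, so does $f$.

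The linearized Cauchy problem has unique solutions, since after lifting to frames $\delta u$ solves a linear symmetric hyperbolic system. So $\delta\y$ is the derivative of a smooth family of solutions of \eqref{eq:red}. By Theorem \ref{thm:abs} iii), $d\Psi_{-\tau}(\delta\y)$ converges to $d(\overline S{}^{-1})(\delta\y(0))$. The map $d(\overline S{}^{-1})$ is injective.
\end{proof}

\begin{lemma}[Reparametrization]\label{lem:repar}
Let $\x\in\CC_\infty$. Near $\tau=\infty$ there is an isometry from the solution with final data $\x$ to the solution with final data $\x^{\alpha,\beta}$. It has the form $(\tau,x)\mapsto((\tau-\beta(x))/\alpha(x),x)+o(1)$.
\end{lemma}

\begin{proof}
For $0\leq s\leq1$ put $\alpha_s=1+s(\alpha-1)$, $\beta_s=s\beta$ and $\x_s=\x^{\alpha_s,\beta_s}\in\CC_\infty$. Then
\[
\p_s\x_s=\gen_{\hat\alpha,\hat\beta}(\x_s),\qquad\hat\alpha=\p_s\alpha_s/\alpha_s,\qquad\hat\beta=\p_s\beta_s/\alpha_s .
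\]
By Theorem \ref{thm:main} b) and compactness, the corresponding solutions $(g_s,\phi_s)$ exist on a common $[T,\infty)\times M$ and are smooth in $s$. Let $f$ solve $\Box_{g_s}f=0$ with limits $(\hat\alpha,\hat\beta)$. Define
\[
\xi_s=f\p_\tau+\eta,\qquad\eta(\tau)=-\int_\tau^\infty(E_af)E_a\,dt=\Oh(e^{-\sigma\tau}).
\]
The variation $\Lie_{\xi_s}(g_s,\phi_s)$ solves the linearization of \eqref{eq:esf}. It keeps the shift zero because $\p_\tau\eta=N^2\mathrm{grad}_hf$. It keeps $\tau$ harmonic because $\Box_{g_s}f=0$. So it solves the linearization of \eqref{eq:red}, with $\delta Z=0$.

We have $\delta h=f\p_\tau h+\Lie_\eta h$, $\delta\nu=\xi_s\nu+\p_\tau f$ and $\delta\phi=\xi_s\phi$. Varying $K=-\frac12h^{-1}\p_\tau h$ and $\psi=\p_\tau\phi$, we find
\[
\delta\y=\gen_{\p_\tau f,\,f}(\y)+\Lie_\eta\y+(0,\delta'K,0,0,\delta'\psi),
\]
where
\[
\delta'K=f\p_\tau K-N^2(\nabla df+d\nu\otimes df+df\otimes d\nu)^\sharp,\qquad\delta'\psi=f\p_\tau\psi+w_aE_af .
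\]
Apply $d\Psi_{-\tau}$ to the three summands.
\begin{itemize}
\item By the group law for \eqref{eq:repar}, the first becomes $\gen_{\p_\tau f,\,f-\tau\p_\tau f}(\Psi_{-\tau}\y)$. This tends to $\p_s\x_s$.
\item The second becomes $\Lie_\eta(\Psi_{-\tau}\y)$, which tends to zero.
\item The third is $f$ times a quadratic pair, plus a quadratic pair linear in $\zeta=df$. Since $f$ grows at most linearly in every $C^k$, its image tends to zero by Lemma \ref{lem:decay}.
\end{itemize}
The $Z$-component of $d\Psi_{-\tau}(\delta\y)$ is $-\frac14\tau^2d\,\delta H_0$, since $\delta Z=\delta J=0$. It tends to zero, because the three limits above are attained exponentially and $H_0(\x_s)=0$ for all $s$. So $\delta\y$ has the same limit as the linearized solution $\p_s(g_s,\phi_s)$. By Lemma \ref{lem:lin},
\[
\p_s(g_s,\phi_s)=\Lie_{\xi_s}(g_s,\phi_s).
\]
Uniformly in $s$, we have $\xi_s=(\hat\alpha\tau+\hat\beta)\p_\tau+\Oh(e^{-\sigma\tau})$. Hence for large $\tau$ the flow $\Phi_s$ of $-\xi_s$ exists for $0\leq s\leq1$, as does its inverse. The pullback $\Phi_s^*(g_s,\phi_s)$ does not depend on $s$. Along the flow, $x$ and $\alpha_s\tau+\beta_s$ are constant up to exponentially small errors. So $\Phi_1$ is the required isometry.
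\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} d)]
Pulling back a solution by a diffeomorphism of $M$ pulls back its final data. With Lemma \ref{lem:repar}, this proves that the condition is sufficient.

Conversely, let $\Phi$ be an isometry near $\tau=\infty$ from the solution for $\x$ to the solution for $\x'$. The function $f=\tau\circ\Phi$ solves the wave equation, so it has limits $(\alpha',\beta')$ by Lemma \ref{lem:lin}. Since $\Phi$ preserves the Kretschmann scalar, c) shows that $f\to\infty$ as $\tau\to\infty$. Hence $\alpha'>0$ everywhere.

Put $\alpha=1/\alpha'$ and $\beta=-\beta'/\alpha'$, and let $\Phi_1$ be the isometry of Lemma \ref{lem:repar}. Then $\tau\circ\Phi_1=\alpha'\tau+\beta'+o(1)$ solves the wave equation with the same limits as $f$, so it equals $f$. Thus the isometry $\Phi\circ\Phi_1^{-1}$ preserves $\tau$. It then also preserves $\p_\tau$, which is determined by $g$ and $\tau$ because the shift is zero. So it has the form $(\tau,x)\mapsto(\tau,\varphi(x))$ for a diffeomorphism $\varphi$ of $M$, and $\varphi^*\x'=\x^{\alpha,\beta}$.
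\end{proof}

\section{Discussion and outlook}

The conjecture in \cite{nrt} is informal, and is phrased for Maurer-Cartan elements modulo gauge transformations. We have proved it in metric variables. Smoothness is asserted in the gauge \eqref{eq:gauge}, and part d) identifies the equivalence classes. We have not put a smooth structure on the quotient, and we do not use or extend the formal series of \cite{nrt}.

Some earlier results cover situations that we do not. The papers \cite{fg1,opr,fgr,fg2} allow a potential for the scalar field, and \cite{af,bo,zh,fg2} are local in space. The papers \cite{fl,af,fg1} treat data that are not subcritical but satisfy an integrability condition, and for these one does not expect an open set of initial data. Also, the foliation in Theorem \ref{thm:form} is harmonic, whereas \cite{opr} produces one of constant mean curvature.

Finally, we have not tried to optimize the number of derivatives in Theorem \ref{thm:abs} ii). It grows as $m(K)$ tends to zero. The linear theory of \cite{li} also has a loss of derivatives that becomes unbounded at the boundary of the subcritical regime. It would be interesting to find the sharp loss for the nonlinear map $S$.

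\end{document}
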